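\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\Top}{\mathrm{Top}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
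\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Smoothing theory for stabilised 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Parametrised smoothing theory fails in dimension 4. We prove that it holds after connected sum with copies of $S^2\times S^2$: in the limit, the space of smooth structures on a compact 4-manifold is weakly equivalent to the space of formally smooth structures. This extends the stabilisation theorems of Wall and Freedman--Quinn to families over any finite complex, with no assumption on the fundamental group or on orientability. As an application, we show that topologically isotopic smooth surfaces in any compact 4-manifold are smoothly isotopic after stabilisation.
\end{abstract}

\maketitle

\section{Introduction}

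This paper determines the effect of connected sum with $S^2\times S^2$ on exotic families of 4-manifolds. By a theorem of Wall \cite{Wal64b}, enough such sums make any two homeomorphic closed simply connected smooth 4-manifolds diffeomorphic. The problem of extending this theorem to families is settled by the following result, which says that the vertical tangent bundle is the only obstruction.

\begin{atheorem}\label{athm:bundles}
Let $N$ be a compact connected topological $4$-manifold with non-empty boundary, and consider $N$-bundles with trivialised boundary over a finite complex.
\begin{enumerate}
\item After stabilisation, every formally smooth structure on such a bundle is homotopic to one induced by a fibrewise smooth structure.
\item If two smooth such bundles are isomorphic as formally smooth bundles, then after stabilisation the underlying homeomorphism is isotopic to a smooth bundle isomorphism.
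\end{enumerate}
\end{atheorem}

Here a \emph{formally smooth structure} is a vector bundle structure on the vertical tangent microbundle, standard near the boundary. \emph{Stabilisation} means fibrewise boundary connected sum with $W_{g,1}$ for large $g$, where $W_g=\#^g(S^2\times S^2)$ and $W_{g,1}$ is the complement of an open ball in $W_g$. A closed manifold is covered by deleting a ball, so its bundles should contain a trivial disc bundle along which to take the sum.

Our point of departure is the work of Knudsen and Kupers \cite{KK24}. They place formally smooth manifolds between smooth and topological ones, and prove that embedding calculus sees a smooth manifold only through its formally smooth structure. They propose to study separately the homotopy fibre of the map from the smooth to the formally smooth moduli space. We use the same factorisation, with stabilisation in the role of embedding calculus, and find that this fibre is exactly what stabilisation destroys. Write $\cS(N)$ and $\cF(N)$ for the spaces of smooth and formally smooth structures on $N$ relative to its boundary. The second is a space of sections of a bundle with fibre $\Top(4)/\OO(4)$.

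\begin{atheorem}\label{athm:main}
For every compact connected topological $4$-manifold $N$ with non-empty boundary, the map
\[\colim_{g\to\infty}\cS(N\natural W_{g,1})\lra\colim_{g\to\infty}\cF(N\natural W_{g,1})\]
is a weak equivalence.
\end{atheorem}

In other dimensions the map $\cS(N)\to\cF(N)$ is itself a weak equivalence \cite{BL74,KS77}. In dimension 4 gauge theory shows that it is not, already on path components \cite{Don87}, and also produces exotic families in every degree \cite{Rub98,AR25}. Lin and Xie \cite{LX23} call the failure of this map to be an equivalence a Type I exotic phenomenon. Theorem \ref{athm:main} says that no such phenomenon is stable.

Earlier stable comparisons concern the lowest degrees. Stable existence and uniqueness of smooth structures were studied in \cite{Wal64b,CS71,LS71,Gom84}, culminating in the sum-stable smoothing theorem of \cite[\S8.6]{FQ90}; see also \cite{Gal24}. Stable isotopy of diffeomorphisms was studied in \cite{Qui86,Sae06,Gab22,GGHKP,OP25}, and the smoothing of pseudo-isotopies in \cite{OPRW25}. We use some of these results, but only for simply connected manifolds and for $S^1\times D^3$. The stable homology of smooth moduli spaces is known by \cite{GRW17}. We know of no earlier comparison of smooth and formally smooth structures in all degrees.

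Formal obstructions need not vanish, but for surfaces they can always be removed. This gives an unconditional result.

\begin{atheorem}\label{athm:surfaces}
Let $\Sigma_0$ and $\Sigma_1$ be compact, smooth, neatly embedded surfaces in a compact connected smooth $4$-manifold $X$. If they are related by a topological ambient isotopy fixed near $\partial X$, then for some $g$ they are related by a smooth ambient isotopy of $X\# W_g$ fixed near the boundary. The connected sum is formed away from both surfaces.
\end{atheorem}

Galvin \cite{Gal24} proved this for simply connected $X$. The general question is the subject of \cite{GOP26}, whose results, to our knowledge, require hypotheses on $\pi_1(X)$ or on the mod 2 homology classes of the surfaces. The matching existence statement for surfaces is due to Cha and Kim \cite{CK25}.

The proof of Theorem \ref{athm:main} starts from the fact that smoothing theory does hold for non-compact 4-manifolds, if families are only required to be submersions. We attach an infinite tube $D^3\times[0,\infty)$ to $N$, smooth the result, and then cut the tube off again. An exotic tube need not contain a smooth 3-disc to cut along, but after stabilisation it does. This is an open condition, so cuts exist locally in any family. A Mayer--Vietoris argument then removes the ambiguity in the choice of cut. Resolving a space of long manifolds by cross-sections is an idea we take from \cite{Seg78,GMTW09}.

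\tableofcontents

\section{Preliminaries}

In this section we set up the spaces that appear in Theorem \ref{athm:main} and state the results we use from the literature. Every topological 4-manifold $U$ comes with a fixed smooth structure near $\partial U$, and corners are allowed. The groups $\Homeo_\partial$ and $\Diff_\partial$ consist of maps fixing a neighbourhood of the boundary. When $U$, or part of it, has a preferred smooth structure, we call that structure \emph{standard}.

\subsection{Families of smoothings}

\begin{definition}
A \emph{family of smoothings} of $U$ over a space $B$ is a maximal atlas on $B\times U$ of charts $(b,u)\mapsto(b,\psi_b(u))$ whose transition maps are smooth in the second variable, with all derivatives jointly continuous. We require it to be standard near $B\times\partial U$. The simplicial set $\cS(U)$ has as $k$-simplices the families over $\Delta^k$.
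\end{definition}

Families pull back along maps of parameter spaces and glue over open covers of $U$. They also glue over finite covers of a polyhedron $B$ by subpolyhedra, since a transition map over $B_1\cap B_2$ extends to nearby points of $B_2$ using a neighbourhood retraction. Hence $\cS(U)$ is a Kan complex, and a simplicial map into it from a triangulated compact polyhedron $B$ is the same thing as a family over $B$.

If $U$ is compact, a family is a smooth fibre bundle by Ehresmann's theorem. Thus, for each smoothing $\sigma$, the map $f\mapsto f^*\sigma$ gives a fibration sequence
\begin{equation}\label{eq:orbit}
\Diff_\partial(U,\sigma)\lra\Homeo_\partial(U)\lra\cS(U).
\end{equation}
If $U$ is not compact, a family is only locally trivial near compact sets.

\begin{lemma}\label{lem:local}
Let $\sigma$ be a family of smoothings of $U$ over $B$, let $b_0\in B$, and let $K\subseteq U$ be compact. For $b$ near $b_0$ there are homeomorphisms $k_b$ of $U$, depending continuously on $b$ and supported in a single compact subset of the interior, such that $k_{b_0}=\id$ and $k_b^*\sigma_b=\sigma_{b_0}$ on a fixed neighbourhood of $K$.
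\end{lemma}

\begin{proof}
Using finitely many charts and cut-off functions, choose a family of $\sigma_b$-smooth embeddings $\iota_b$ of a neighbourhood of $K$ into a Euclidean space, independent of $b$ near $\partial U$. Project the image of $\iota_b$ to that of $\iota_{b_0}$ along a tubular neighbourhood, and invert. For $b$ near $b_0$ this gives open embeddings $e_b$ of a fixed neighbourhood of $K$ into $U$ which are smooth from $\sigma_{b_0}$ to $\sigma_b$. They equal the inclusion for $b=b_0$, and near $\partial U$ for all $b$. By the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK71}, for $b$ near $b_0$ they agree near $K$ with homeomorphisms $k_b$ as required.
\end{proof}

\subsection{Formally smooth structures}

We use a model that receives a strict map from $\cS(U)$.

\begin{definition}
A \emph{family of formal smoothings} of $U$ over $B$ is the germ, along the set of points $(b,u,u)$, of a fibrewise smooth structure on the projection $(B\times U)\times U\to B\times U$. We require it to be standard for $u$ near $\partial U$. These families define a Kan complex $\cF(U)$. A family of smoothings $\sigma$ determines one, denoted $d\sigma$, by ignoring the parameter $u$.
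\end{definition}

A formal smoothing is thus a germ of a smooth structure at each point $u$, varying continuously with $u$. The tangent spaces of these germs form a vector bundle, which is identified with the tangent microbundle by a contractible choice of exponential map. So $\cF(U)$ models the space of formally smooth structures on $U$ in the sense of \cite{KK24}. Equivalently, it is the space of sections, fixed on $\partial U$, of a bundle over $U$ with fibre $\Top(4)/\OO(4)$ \cite[Essay V]{KS77}.

A family of formal smoothings is an object over $B\times U$. We may therefore reparametrise it in a way that depends on $u$, by pulling back along a map $B'\times U\to B\times U$ over $U$.

\begin{theorem}[Quinn, Lashof--Taylor; {\cite[Theorems 8.3B and 8.7A]{FQ90}}]\label{thm:top4}
For $i\leq4$, the group $\pi_i(\Top(4)/\OO(4))$ is $\Z/2$ if $i=3$ and trivial otherwise.
\end{theorem}

In particular, $\pi_0\cF(N)\cong H^3(N,\partial N;\Z/2)$ for a compact smooth manifold $N$. If $f\colon N\to N'$ is a homeomorphism of smooth manifolds that is smooth near the boundary, the class of the pulled-back structure is the relative Kirby--Siebenmann invariant $\ks(f)$.

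\begin{definition}
Fix a formal smoothing $\varphi$ of $U$. On any part of $U$ that has a standard smooth structure, $\varphi$ will be the standard one. Let $\cX(U)$ be the homotopy fibre of $d\colon\cS(U)\to\cF(U)$ over $\varphi$. A family in $\cX(U)$ over $B$ is a pair $(\sigma,\gamma)$, where $\sigma$ is a family of smoothings over $B$ and $\gamma$ is a family of formal smoothings over $B\times I$ with $\gamma_0=d\sigma$ and $\gamma_1=\varphi$.
\end{definition}

We say that $(\sigma,\gamma)$ is \emph{standard near} a closed set $C$ if, on a neighbourhood of $C$, the family $\sigma$ is standard and the path $\gamma$ is constant. This always holds for $C=\partial U$. A \emph{deformation} of a family over $B$ is an extension to $B\times I$. It is \emph{supported in} a compact set $K\subseteq U$ if it is independent of the new coordinate outside $K$.

\begin{lemma}\label{lem:lift}
Let $(\sigma,\gamma)$ be a family in $\cX(U)$. A deformation of $\sigma$ supported in a compact subset $K$ of the interior lifts to a deformation of $(\sigma,\gamma)$ supported in any given compact neighbourhood of $K$ in the interior.
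\end{lemma}

\begin{proof}
Write $\sigma_s$ for the deformation. The formulas $\Gamma(s,0)=d\sigma_s$ and $\Gamma(0,t)=\gamma_t$ define a family of formal smoothings with extra parameter in $\Lambda=I\times\{0\}\cup\{0\}\times I$. Choose a retraction $r\colon I^2\to\Lambda$ with $r(s,1)=(0,1)$ for all $s$, and a function $\lambda\colon U\to I$ that equals $1$ on $K$ and is supported in the given neighbourhood. Define the deformed path at the point $u$ to be $t\mapsto\Gamma(r(s\lambda(u),t))$. It ends at $\varphi$, and it starts at $d\sigma_s$ because $d\sigma_s$ is independent of $s$ outside $K$.
\end{proof}

\subsection{Smoothing theory for open manifolds}

The following theorem has no restriction on the dimension. It is essential here that families of smoothings are not required to be locally trivial.

\begin{theorem}[Lashof, Kirby--Siebenmann; \cite{Las71}, {\cite[Essay V, \S1]{KS77}}]\label{thm:open}
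If $U$ is connected and non-compact, then $d\colon\cS(U)\to\cF(U)$ is a weak equivalence. Equivalently, $\cX(U)$ is weakly contractible for every $\varphi$.
\end{theorem}

\begin{remark}
These references use families that are also smooth in the parameter, which does not affect the weak homotopy type. In the form above, the theorem is an instance of Gromov's $h$-principle for invariant microflexible sheaves on open manifolds \cite[\S2.2.2]{Gro86}. Microflexibility follows from the argument of Lemma \ref{lem:local}, and $\cF$ is Gromov's sheaf of formal sections of $\cS$.
\end{remark}

\subsection{Stabilisation}

Let $N$ be compact and connected, with a distinguished boundary component. Extension by the standard structure gives inclusions $\cS(N\natural W_{g,1})\subseteq\cS(N\natural W_{g+1,1})$. We write $\cS_\infty(N)$ for their union, and define $\cF_\infty(N)$ and $\cX_\infty(N)$ in the same way. The last of these is the homotopy fibre of the map in Theorem \ref{athm:main} over $\varphi\in\cF(N)$.

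\begin{lemma}\label{lem:sequence}
Let $N=V_0\subseteq V_1\subseteq\cdots$, where $V_{i+1}$ is obtained from $V_i$ by finitely many boundary connected sums with manifolds $W_{n,1}$, $n\geq0$, along the distinguished boundary component. Suppose that $n>0$ infinitely often. Then $\colim_i\cX(V_i)\cong\cX_\infty(N)$, and likewise for $\cS$ and $\cF$.
\end{lemma}

\begin{proof}
The colimit consists of the families on $\Omega=\bigcup_i\operatorname{int}V_i$ that are standard outside a compact set. Exhaust $\Omega$ by complements $V_i'$ of open collars in the $V_i$, such that each $V_i'$ lies in the interior of the next and $\varphi$ is standard outside $V_0'$. The region between $V_i'$ and $V_{i+1}'$ is diffeomorphic to the connected sum of $\partial N\times I$ with copies of $S^2\times S^2$, all on the distinguished component. By the disc theorem, $\Omega$ is independent of the sequence up to a homeomorphism that is the identity on $V_0'$ and smooth elsewhere.
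\end{proof}

\subsection{Simply connected 4-manifolds}

We use the following facts.

\begin{theorem}\label{thm:classical}\leavevmode
\begin{enumerate}[(i)]
\item \textup{(Freedman \cite{Fre82})} A compact simply connected topological $4$-manifold with boundary $S^3$, whose intersection form is even of rank $2n$ and signature $0$, is homeomorphic to $W_{n,1}$ relative to the boundary.
\item \textup{(Wall \cite{Wal64b})} If that manifold is smooth, then its boundary connected sum with some $W_{g,1}$ is diffeomorphic to $W_{n+g,1}$ relative to the boundary.
\item \textup{(Wall \cite{Wal64a})} Every isometry of $H_2(W_{n,1})$ is induced by an element of $\Diff_\partial(W_{n,1})$.
\item \textup{(Perron, Quinn \cite{Per86,Qui86,GGHKP,OP25})} An element of $\Homeo_\partial(W_{n,1})$ that acts trivially on $H_2$ is isotopic to the identity.
\item \textup{(Kreck, Quinn \cite{Kre79,Qui86,Sae06,GGHKP})} An element of $\Diff_\partial(W_{n,1})$ that acts trivially on $H_2$ is isotopic to the identity in $\Diff_\partial(W_{n+g,1})$ for some $g$.
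\item \textup{(Rokhlin, Kirby--Siebenmann \cite[\S10.2]{FQ90})} A closed spin topological $4$-manifold that admits a formal smoothing has signature divisible by $16$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:low}
The space $\cS_\infty(D^4)$ is connected and has abelian fundamental group. The commutator subgroup of $\pi_1\cF_\infty(D^4)$ is central.
\end{corollary}

\begin{proof}
Let $\sigma$ be a smoothing of $W_{n,1}$. By (ii), after stabilisation some $h\in\Homeo_\partial$ pulls $\sigma$ back to the standard structure. By (iii) we may assume that $h$ acts trivially on $H_2$, so that it is isotopic to the identity by (iv). This proves connectedness. By (v), the map $\pi_0\Diff_\partial\to\pi_0\Homeo_\partial$ is injective in the colimit. So \eqref{eq:orbit} exhibits $\pi_1\cS_\infty(D^4)$ as a quotient of the abelian group $\colim_n\pi_1\Homeo_\partial(W_{n,1})$.

Put $T=\Top(4)/\OO(4)$. As $W_{n,1}$ is parallelisable, $\cF(W_{n,1})\simeq\Map_*(W_n,T)$. This is the homotopy fibre of a map $\Map_*(\bigvee S^2,T)\to\Map_*(S^3,T)$. Its fundamental group is therefore a central extension of a subgroup of the abelian group $\bigoplus\pi_3(T)$. The last claim follows on passing to the colimit.
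\end{proof}

\section{Cross-sections}

The goal of this section is to prove Proposition \ref{prop:cut}, which says that families of structures on a stabilised tube can be cut, locally in the parameter space.

\subsection{The stabilised tube}

We refer to the $\R$-coordinate on $D^3\times\R$ as \emph{height}, to $\partial D^3\times\R$ as the \emph{side}, and to $D^3\times\{a\}$ as \emph{level} $a$.

\begin{construction}
For each $a\in\Z$ and $j\geq1$, choose two closed 3-discs in the side. One lies at heights strictly between $a+\frac1{j+2}$ and $a+\frac1{j+1}$, and the other is its mirror image below level $a$. Let $P_g$ be the smooth manifold obtained from $D^3\times\R$ by boundary connected sum with a copy of $W_{1,1}$ at each of the discs with $|a|\leq g$ and $j\leq g$.

For $a<b$ in $\Z\cup\{\pm\infty\}$, let $P_g(a,b)$ be the closed part of $P_g$ between levels $a$ and $b$, and put
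\[\cX(a,b)=\colim_g\cX(P_g(a,b)).\]
Define $\cS(a,b)$ and $\cF(a,b)$ in the same way.
\end{construction}

If $a$ and $b$ are finite, then $\cX(a,b)\cong\cX_\infty(D^4)$ by Lemma \ref{lem:sequence}. If either is infinite, then $\cX(a,b)$ is weakly contractible by Theorem \ref{thm:open}.

We will treat two sequences of non-compact manifolds $U_g$ at the same time.
\begin{enumerate}[(a)]
\item $U_g=P_g$. In this case $a$ ranges over all integers.
\item $U_g=N\cup_{D^3}P_g(0,\infty)$, where $N$ is compact and connected with any formal smoothing $\varphi$, and the gluing is along a disc in the distinguished component of $\partial N$. In this case $a$ ranges over the positive integers.
\end{enumerate}
In either case, let $\cX=\colim_g\cX(U_g)$, and let $\cX^a\subseteq\cX$ be the simplicial subset of families that are standard near level $a$.

\begin{proposition}\label{prop:cut}
In both cases, the union $\bigcup_a\cX^a$ is weakly contractible.
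\end{proposition}

\subsection{A single cross-section}

Let $Z=D^3\times[-1,1]$. Form $Z_m$ from $Z$ by boundary connected sum with $m$ copies of $W_{1,1}$ along the side below level $0$, and with $m$ copies along the side above it.

\begin{lemma}\label{lem:single}
Let $\sigma$ be a smoothing of a neighbourhood of $Z$ in $D^3\times\R$ that is standard near the side. Suppose that $d\sigma$ is joined to the standard formal smoothing by a path that is constant near the side. Then for all large $m$ there is an isotopy $h_s$ of $Z_m$, fixed near $\partial Z_m$, such that $h_0=\id$ and $h_1^*\sigma$ is standard near level $0$.
\end{lemma}

\begin{proof}
In this proof, smoothness refers to $\sigma$, extended by the standard structure over the summands.

\emph{Step 1: a smooth hypersurface.} Approximate the height by a smooth function that agrees with it near the side and has $0$ as a regular value. Let $Y\subseteq D^3\times(-1,1)$ be the component of the zero set that contains $\partial D^3\times\{0\}$. Since $Z$ is contractible, $Y$ cuts it into pieces $Z_-$ and $Z_+$, containing the bottom and the top respectively. These inherit spin structures from $Z$. The boundary of $Z_-$ is the closed spin 3-manifold obtained by capping off $Y$ with a ball. By \cite{Kap79}, it is also the spin boundary of a smooth manifold $V$ made of one 0-handle and some 2-handles.

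Run through the given path of formal smoothings as the height descends from below $Y$ to the bottom of $Z$. This gives $Z_-$ a formal smoothing that comes from a smooth collar near $\partial Z_-$. So the closed spin manifold $Z_-\cup-V$ has a formal smoothing, and its signature is divisible by $16$ by Theorem \ref{thm:classical}(vi). The intersection form of $Z_-$ vanishes, because $Z_-$ lies in a contractible manifold. Hence the signature of $V$ is divisible by $16$. A punctured K3 surface is a spin manifold made of a 0-handle and 2-handles. By adding copies of it with a suitable orientation, we may assume that $V$ has signature $0$.

\emph{Step 2: surgery to a disc.} Turning $V$ upside down, we obtain a framed link $L$ in the interior of $Y$ such that surgery on $L$ turns $Y$ into a 3-disc $\Delta$. The trace $C$ of this surgery is spin, compatibly with $Y$. Put
\[Z'=Z_-\cup_Y C\cup_\Delta(-C)\cup_Y Z_+.\]
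This manifold is spin, and it is the result of smooth surgery on $Z$ along the circles of $L$. As $Z$ is simply connected and 4-dimensional, $L$ is smoothly isotopic in the interior of $Z$ to a trivial link in a small ball. Since $Z'$ is spin, it follows that $Z'$ is diffeomorphic to the connected sum of $Z$ with copies of $S^2\times S^2$, by a map that is the identity near $\partial Z$.

The disc $\Delta$ cuts $Z'$ into two spin manifolds with boundary $S^3$. Both are simply connected, by van Kampen's theorem. The lower one is a punctured copy of $Z_-\cup-V$, so it has signature $0$. Since $Z'$ has signature $0$, so does the upper one. By Theorem \ref{thm:classical}(i), they are homeomorphic to $W_{m_-,1}$ and $W_{m_+,1}$ for some $m_\pm$.

Let $m\geq\max(m_-,m_+)$. Add $m-m_-$ summands $S^2\times S^2$ below $\Delta$ and $m-m_+$ above it. The result is diffeomorphic to $Z\# W_{2m}$, and hence to $Z_m$. We conclude that $Z_m$ contains a smooth 3-disc $\Delta$ that agrees with level $0$ near its boundary, and both of whose sides are homeomorphic to $W_{m,1}$.

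\emph{Step 3: the isotopy.} Define $h$ to be the identity near $\partial Z_m$. Near level $0$, define it to be a diffeomorphism from a standard bicollar of that level to a smooth bicollar of $\Delta$. This is possible because every diffeomorphism of $S^2$ extends over $D^3$. By Theorem \ref{thm:classical}(i), $h$ extends over the two remaining pieces to an element of $\Homeo_\partial(Z_m)$. By construction, $h^*\sigma$ is standard near level $0$.

The structure $\sigma$ is standard on the summands and near the side. So the interior of $Z_m$ contains a smoothly embedded copy of $W_{2m,1}$ that carries all of $H_2(Z_m)$. By Theorem \ref{thm:classical}(iii), there is a diffeomorphism $w$ supported in this copy such that $wh$ acts trivially on $H_2$. We have $(wh)^*\sigma=h^*\sigma$. Since $Z_m$ is homeomorphic to $W_{2m,1}$, Theorem \ref{thm:classical}(iv) provides an isotopy from the identity to $wh$.
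\end{proof}

\subsection{Cross-sections in families}

The \emph{slab} of $a$ is the part of the interior of $U_g$ at heights strictly between $a-\frac12$ and $a+\frac12$, including the summands attached there. Distinct integers have disjoint slabs.

\begin{lemma}\label{lem:nearby}
Let $x$ be a family in $\cX(U_g)$ over a compact polyhedron $B$. Fix $b_0\in B$ and a level $a$. After increasing $g$, there are a neighbourhood $B_0$ of $b_0$ and a deformation of $x|_{B_0}$, supported in a compact subset of the slab of $a$, to a family that is standard near level $a$.
\end{lemma}

\begin{proof}
Write $x=(\sigma,\gamma)$, and assume that $g\geq\max(|a|,1)$. The part of $U_g$ at heights within $\frac1{g+2}$ of $a$ is a copy of $Z$, and the corresponding part of $U_{g+m}$ is a copy of $Z_m$. The path $\gamma_{b_0}$ shows that Lemma \ref{lem:single} applies to $\sigma_{b_0}$. Pass to $U_{g+m}$ for large $m$, and let $h_s$ be the resulting isotopy.

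Apply Lemma \ref{lem:local} to the part of $U_{g+m}$ at heights strictly between $a\pm\frac12$, with $K$ the image of level $a$ under $h_1$. We obtain homeomorphisms $k_b$ for $b$ in a neighbourhood $B_0$ of $b_0$, which we take to be a compact cone with vertex $b_0$. Let $c\colon B_0\times I\to B_0$ be a homotopy from the constant map at $b_0$ to the identity. Then
\[(b,s)\longmapsto(k_{c(b,s)}\circ h_s)^*\sigma_b\]
is a deformation of $\sigma|_{B_0}$ supported in a compact subset of the slab. It ends at a family that is standard near level $a$. By Lemma \ref{lem:lift}, it lifts to a deformation of $x|_{B_0}$ with support of the same kind.

We may thus assume that all the $\sigma_b$ are standard on a thin region $R=D^3\times(a-\eta,a+\eta)$. Over $R$, the paths $\gamma_b$ form a map
\[B_0\lra\Omega\cF(R)\simeq\Omega^4(\Top(4)/\OO(4)).\]
The source is contractible and the target is connected, by Theorem \ref{thm:top4}. So there is a homotopy $\Gamma_s$ from this map to the constant loop. Choose a compactly supported function $\rho\colon(a-\eta,a+\eta)\to I$ that equals $1$ near $a$. Deform $\gamma$ by using $\Gamma_{s\rho(y)}$ at points of height $y$. This makes $\gamma$ constant near level $a$. The deformation is supported in a compact subset of the slab, because $\Gamma$ is constant near the side.
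\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
By Theorem \ref{thm:open}, $\cX$ is weakly contractible. So it suffices to show that every map of a finite polyhedral pair $(B,B')$ to $(\cX,\bigcup_a\cX^a)$ can be deformed, as a map of pairs, into $\bigcup_a\cX^a$. After subdivision, such a map is given by a family $x$ in some $\cX(U_g)$ such that each simplex of $B'$ is standard near some level. Let $k=\dim B$, and choose distinct levels $a_0,\dots,a_k$ different from the finitely many that are used on $B'$.

Apply Lemma \ref{lem:nearby} to every point of $B$ and to each $a_j$. By compactness, a single value of $g$ suffices. Moreover, there is a subdivision of $B$ so fine that, over the closed star of each vertex and for each $j$, there is a deformation for $a_j$ as in that lemma.

For a simplex $\tau$ of this subdivision, let $\lambda_\tau\colon B\to I$ be the barycentric coordinate of its barycentre in the barycentric subdivision, and put
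\[\mu_\tau=\min\{1,(k+1)\lambda_\tau\}.\]
The support of $\mu_\tau$ lies in the closed star of a vertex of $\tau$. Over that support, perform a deformation for the level $a_{\dim\tau}$, running it at the parameter $b$ only until time $\mu_\tau(b)$.

These deformations do not interfere with each other. For distinct simplices of the same dimension, the sets $\{\mu_\tau>0\}$ are disjoint. For simplices of different dimensions, the deformations are supported in disjoint slabs. So they combine to a deformation of $x$ over $B$. It changes nothing near the levels used on $B'$, so it is a homotopy of pairs.

At each point of $B$ at most $k+1$ of the $\lambda_\tau$ are non-zero, and they sum to $1$. Hence the subpolyhedra $\{\mu_\tau=1\}$ cover $B$. Over $\{\mu_\tau=1\}$, the final family is standard near level $a_{\dim\tau}$. After a further subdivision making these subpolyhedra into subcomplexes, the final family is a map to $\bigcup_a\cX^a$.
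\end{proof}

\section{Stable smoothing theory}

In this section we prove Theorems \ref{athm:bundles} and \ref{athm:main}. We first use case (a) of Proposition \ref{prop:cut} to treat the disc. Case (b) then reduces the general statement to this one.

\subsection{The disc}

\begin{proposition}\label{prop:disc}
For the standard formal smoothing of $D^4$, the space $\cX_\infty(D^4)$ is weakly contractible.
\end{proposition}

\begin{proof}
We work in case (a). Let $\cX_c$ be the union of the $\cX(a,b)$ with $a$ and $b$ finite, under extension by the standard structure, and define $\cS_c$ and $\cF_c$ in the same way. By Lemma \ref{lem:sequence}, the space $\cX_c$ and all of these $\cX(a,b)$ are isomorphic to $\cX_\infty(D^4)$, and likewise for $\cS$ and $\cF$. We do not claim that the inclusions between them are equivalences.

For $a_0<\dots<a_p$, cutting along the levels gives an isomorphism
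\[\cX^{a_0}\cap\dots\cap\cX^{a_p}\cong\cX(-\infty,a_0)\times\prod_{i=1}^p\cX(a_{i-1},a_i)\times\cX(a_p,\infty),\]
in which the two outer factors are weakly contractible. So the Mayer--Vietoris spectral sequence of the cover by the $\cX^a$ has
\[E^1_{p,q}=\bigoplus_{a_0<\dots<a_p}H_q\Big(\prod_{i=1}^p\cX(a_{i-1},a_i)\Big).\]
The differential $d^1$ is an alternating sum of face maps. The first and last faces drop a factor, and the others glue two adjacent factors. By Proposition \ref{prop:cut}, the spectral sequence converges to the homology of a point.

\emph{Step 1: $\cX_c$ is connected.} Put $A=\pi_1\cF_c$, and let $A_0\subseteq A$ be the image of $\pi_1\cS_c$. By Corollary \ref{cor:low}, $\cS_c$ is connected. So $\pi_0\cX_c$ is the set of cosets of $A_0$ in $A$. Explicitly, for a vertex $(\sigma,\gamma)$ choose a path of smoothings from the standard one to $\sigma$. Its image under $d$, followed by $\gamma$, is a loop representing the coset. Let
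\[\theta\colon\pi_0\cX_c\lra Q=A/(A_0[A,A])\]
be the resulting surjection onto an abelian group.

Let $x\in\cX(a,b)$ and $y\in\cX(b,c)$ be vertices, and let $x\cup y\in\cX(a,c)$ be their union. Since $\cS(a,b)$ and $\cS(b,c)$ are connected, we can choose the paths for $x$ and $y$ within these spaces. It follows that $\theta(x\cup y)=\theta(x)+\theta(y)$. Thus $\theta$ defines a homomorphism $E^1_{1,0}\to Q$ that vanishes on the image of $d^1$.

Now $E^2_{1,0}=E^\infty_{1,0}=0$. If $e\in\cX(a,b)$ is the standard vertex, then $[x]-[e]$ is a $d^1$-cycle, and hence a boundary. So $\theta(x)=\theta(e)=0$ for every $x$. Therefore $Q=0$, that is, $A=A_0[A,A]$. The subgroup $[A,A]$ is central by Corollary \ref{cor:low}. So $[A,A]=[A_0,A_0]\subseteq A_0$, and $A=A_0$.

\emph{Step 2: $\cX_c$ is acyclic.} Let $q\geq1$, and suppose that the reduced homology of $\cX_\infty(D^4)$ vanishes in degrees below $q$. Then rows $1,\dots,q-1$ of the $E^1$-page vanish. Row $0$ is the chain complex of the simplex with vertex set $\Z$, so $E^2_{p,0}=0$ for $p>0$. Consequently $E^2_{1,q}=E^\infty_{1,q}=0$.

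We have $E^1_{0,q}=0$, and by the K\"unneth theorem,
\[E^1_{1,q}=\bigoplus_{a<b}H_q(\cX(a,b)),\qquad E^1_{2,q}=\bigoplus_{a<b<c}H_q(\cX(a,b))\oplus H_q(\cX(b,c)).\]
Up to sign, $d^1$ sends a class in $H_q(\cX(a,b))$ or $H_q(\cX(b,c))$ to the difference between that class and its image in $H_q(\cX(a,c))$. So the natural surjection $E^1_{1,q}\to H_q(\cX_c)$ factors through $E^2_{1,q}=0$. This shows that $H_q(\cX_c)=0$, and the claim follows by induction on $q$.

\emph{Step 3: $\cX_c$ is simply connected.} In the exact sequence
\[\pi_2\cF_c\lra\pi_1\cX_c\lra\pi_1\cS_c,\]
both outer groups are abelian, the right-hand one by Corollary \ref{cor:low}. So $\pi_1\cX_c$ is solvable. It is perfect by Step 2, and hence trivial. The Hurewicz theorem completes the proof.
\end{proof}

\begin{remark}
Step 3 cannot be replaced by a formal argument. If $G$ is an acyclic group, the monoid $\coprod_n(BG)^n$ has the same classifying space as $\mathbb N$, up to weak equivalence, although $\colim_n(BG)^n$ is not contractible unless $G$ is trivial.
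\end{remark}

\subsection{Proof of Theorems \ref{athm:bundles} and \ref{athm:main}}

\begin{proof}[Proof of Theorem \ref{athm:main}]
We must show that the homotopy fibre over every vertex $\varphi$ of the target is weakly contractible. Replacing $N$ by some $N\natural W_{g,1}$, we may assume that $\varphi\in\cF(N)$. The homotopy fibre is then $\cX_\infty(N)$.

We work in case (b). For $a\geq1$, let $\cY^a\subseteq\cX^a$ consist of the families that are standard near all heights $\geq a$. In other words,
\[\cY^a=\colim_g\cX(N\cup P_g(0,a)).\]
By Lemma \ref{lem:sequence}, $\bigcup_a\cY^a\cong\cX_\infty(N)$. For $a_0<\dots<a_p$, the inclusion of $\bigcap_i\cY^{a_i}$ into $\bigcap_i\cX^{a_i}$ is the inclusion of the first factor
\[\cY^{a_0}\lra\cY^{a_0}\times\prod_{i=1}^p\cX(a_{i-1},a_i)\times\cX(a_p,\infty).\]
The other factors are weakly contractible, by Proposition \ref{prop:disc} and Theorem \ref{thm:open}. So the inclusion $\bigcup_a\cY^a\subseteq\bigcup_a\cX^a$ is a weak equivalence on every finite intersection of members of these covers. By the gluing lemma, it is a weak equivalence. Its target is weakly contractible by Proposition \ref{prop:cut}.
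\end{proof}

\begin{proof}[Proof of Theorem \ref{athm:bundles}]
Let $E\to B$ be a topological $N$-bundle with trivialised boundary, and let $E_g$ be its stabilisation by $W_{g,1}$. The space $\cS(E_g)$ of fibrewise smooth structures is the space of sections of the associated bundle over $B$ with fibre $\cS(N\natural W_{g,1})$. The same is true for the space $\cF(E_g)$ of formally smooth structures. Since $B$ is finite, taking sections commutes with the colimit over $g$. So Theorem \ref{athm:main} gives a weak equivalence
\[\colim_g\cS(E_g)\lra\colim_g\cF(E_g).\]
Surjectivity on path components is (1).

For (2), let $f\colon(E,\sigma)\to(E',\sigma')$ be the underlying homeomorphism of a formal isomorphism. Then $\sigma$ and $f^*\sigma'$ lie in the same component of $\cF(E)$. So they are joined by a path in $\cS(E_g)$ for some $g$. This path is a smooth bundle over $B\times I$. Trivialising it along $I$ gives an isotopy $k_s$ of bundle homeomorphisms with $k_0=\id$ and $k_1^*f^*\sigma'=\sigma$. Then $fk_1$ is a smooth isomorphism isotopic to $f$.
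\end{proof}

\subsection{Remarks on diffeomorphism groups}

Taking $B$ to be a point in Theorem \ref{athm:bundles}(2) gives the uniqueness part of the sum-stable smoothing theorem, with isotopy rather than pseudo-isotopy as its conclusion (compare \cite[\S8.6]{FQ90} and \cite{Gal24}).

\begin{corollary}
Let $f\colon N\to N'$ be a homeomorphism of compact connected smooth $4$-manifolds with non-empty boundary that is smooth near the boundary. Then $f$ is isotopic to a diffeomorphism after stabilisation, relative to the boundary, if and only if $\ks(f)=0$.
\end{corollary}

\begin{proof}
The invariant $\ks(f)$ is the obstruction to making $f$ a formal isomorphism, and stabilisation changes neither it nor the group $H^3(N,\partial N;\Z/2)$.
\end{proof}

Taking $N=D^4$ in Theorem \ref{athm:main}, and using \eqref{eq:orbit} and Corollary \ref{cor:low}, we obtain a 4-dimensional form of Morlet's theorem.

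\begin{corollary}
There is a weak equivalence
\[\colim_g\Homeo_\partial(W_{g,1})/\Diff_\partial(W_{g,1})\simeq\colim_g\Map_*(W_g,\Top(4)/\OO(4)).\]
\end{corollary}

The number of stabilisations in our proof comes from Lemma \ref{lem:single} and compactness. It depends on the family, and we obtain no bound on it. In particular, the following remains untouched.

\begin{question}
Which elements of $\pi_{k+4}(\Top(4)/\OO(4))$ come from $\pi_k\cS(D^4)$, with no stabilisation?
\end{question}

\section{Topologically isotopic surfaces}

The goal of this section is to prove Theorem \ref{athm:surfaces}. We use Theorem \ref{athm:main} to reduce the problem to one obstruction in $\Z/2$ for each component of the surface, and we then change the topological isotopy to cancel these obstructions.

\subsection{The formal obstruction}

Let $N$ be a compact connected smooth 4-manifold with smooth structure $\sigma_0$. Let $\Sigma\subseteq N$ be a compact, smooth, neatly embedded surface, with a thin closed tubular neighbourhood $\nu$ and exterior $N'$. Note that $N'$ is connected. We stabilise along a disc in $\partial N$ that misses $\nu$.

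Call a path $f_s$ in $\Homeo_\partial(N)$ \emph{admissible} if $f_0=\id$ and $f_1$ is smooth near $\nu$. Restriction gives a fibration sequence
\begin{equation}\label{eq:restrict}
\cF(N')\lra\cF(N)\lra\cF_\nu,
\end{equation}
where $\cF_\nu$ is the space of germs near $\nu$ of formal smoothings that are standard near $\partial N$. For an admissible path, the restrictions of $d(f_s^*\sigma_0)$ form a loop in $\cF_\nu$. By Theorem \ref{thm:top4}, this loop has a class
\[o(f)\in\pi_1\cF_\nu\cong H^2(\Sigma,\partial\Sigma;\Z/2).\]

\begin{proposition}\label{prop:obstruction}
If $o(f)=0$, then $\Sigma$ and $f_1(\Sigma)$ are smoothly isotopic after stabilisation.
\end{proposition}

\begin{proof}
The structure $f_1^*\sigma_0$ lies in $\cS(N')$. Together with the path $f_s^*\sigma_0$, it defines a point in the homotopy fibre of $\cS_\infty(N')\to\cS_\infty(N)$ over $\sigma_0$. Apply Theorem \ref{athm:main} to $N$ and to $N'$. By \eqref{eq:restrict}, this homotopy fibre is weakly equivalent to $\Omega\cF_\nu$, and our point lies in the component $o(f)=0$.

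So, after stabilisation, there is a path in $\cS(N')$ from $f_1^*\sigma_0$ to $\sigma_0$ whose concatenation with $f_s^*\sigma_0$ is a nullhomotopic loop in $\cS(N)$. By \eqref{eq:orbit}, this path has the form $(f_1k_s)^*\sigma_0$ for a path $k_s$ in $\Homeo_\partial(N')$ starting at the identity. Then $f_1k_1$ is a diffeomorphism that carries $\Sigma$ to $f_1(\Sigma)$. It is joined to the identity by a path of homeomorphisms whose image in $\cS(N)$ is nullhomotopic. By \eqref{eq:orbit} again, it is smoothly isotopic to the identity.
\end{proof}

The next lemma provides a local modification that changes the obstruction. The homeomorphism it uses is the one that appears in Galvin's treatment of the simply connected case \cite{Gal24}. We recall its construction.

\begin{lemma}\label{lem:loop}
Let $D^2\subseteq D^4\subseteq W_{k,1}$ be the standard disc. For some $k$, there is an admissible path $l_s$ in $\Homeo_\partial(W_{k,1})$ such that $l_1$ is the identity near $D^2$ and $o(l)\neq0$.
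\end{lemma}

\begin{proof}
The exterior of the disc is $V=(S^1\times D^3)\# W_k$, and $\pi_0\cF(V)\cong\Z/2$. By Theorem \ref{athm:main}, for large $k$ some smoothing $\sigma$ of $V$ represents the non-zero class. Glue $(V,\sigma)$ to the standard $-V$ along the boundary. The result is a closed spin manifold of signature $0$ with a map to $S^1$. It is nullbordant, because the signature detects $\Omega_4^{\mathrm{Spin}}(S^1)\cong\Z$. By Kreck's stable diffeomorphism theorem \cite[Theorem 2]{Kre99}, after increasing $k$ the two smoothings are diffeomorphic relative to the boundary. So there is $l\in\Homeo_\partial(V)$ with $\ks(l)\neq0$.

Extend $l$ by the identity to $W_{k,1}$. By Theorem \ref{thm:classical}(iii), we may compose it with a diffeomorphism supported in the summand $W_k$ so that it acts trivially on $H_2(W_{k,1})$. This keeps $\ks(l)$ non-zero. By Theorem \ref{thm:classical}(iv), there is a path $l_s$ from the identity to $l$. The connecting map $\pi_1\cF_\nu\to\pi_0\cF(V)$ of \eqref{eq:restrict} sends $o(l)$ to $\ks(l)$, so $o(l)\neq0$.
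\end{proof}

\subsection{Proof of Theorem \ref{athm:surfaces}}

Let $f_s$ be the given isotopy, with $f_0=\id$ and $f_1(\Sigma_0)=\Sigma_1$. Choose a ball $D$ in the interior of $X$ that misses both surfaces.

We first arrange that $f_s$ fixes $D$. The space of topological embeddings of a 4-ball in a 4-manifold is weakly equivalent to its topological frame bundle. Since $X\setminus\Sigma_1\to X$ is 1-connected, the path $f_s|_D$ is therefore homotopic, relative to its endpoints, to a path of embeddings in $X\setminus\Sigma_1$. By isotopy extension \cite{EK71}, the latter is covered by an ambient isotopy $k_s$ supported away from $\Sigma_1$. Replace $f_s$ by $k_s^{-1}f_s$. Then $f_s|_D$ is a nullhomotopic loop, so by parametrised isotopy extension we may assume that it is constant.

Next, a homeomorphism of surfaces is isotopic to a diffeomorphism, and normal bundles of locally flat surfaces are unique up to ambient isotopy \cite[\S9.3]{FQ90}. So, after a further isotopy supported near $\Sigma_1$ and preserving it, $f_1$ is smooth near $\Sigma_0$. Let $N$ be the complement of a smaller open ball in $D$. Then $f_s$ is an admissible path for $\Sigma_0\subseteq N$. We stabilise along the new boundary sphere.

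The group $H^2(\Sigma_0,\partial\Sigma_0;\Z/2)$ is a sum of copies of $\Z/2$, one for each component of $\Sigma_0$. Suppose that $o(f)$ is non-zero on some component. After stabilisation, $N$ contains a copy of $W_{k,1}$ that meets $\Sigma_0$ in the standard disc, lying in that component: join a small ball centred on the component to $k$ of the summands by a tube. Extend the path $l_s$ of Lemma \ref{lem:loop} by the identity outside this copy.

Consider the path that consists of $l_s$ followed by $f_sl_1$. Since $l_1$ is the identity near $\Sigma_0$, this path is admissible, its endpoint carries $\Sigma_0$ to $\Sigma_1$, and its obstruction is $o(l)+o(f)$. The class $o(l)$ is the image of the generator under extension by zero
\[H^2(D^2,\partial D^2;\Z/2)\lra H^2(\Sigma_0,\partial\Sigma_0;\Z/2).\]
So it is non-zero on the chosen component and zero on the others. Repeating this for each component as needed, we obtain an admissible path whose obstruction vanishes.

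By Proposition \ref{prop:obstruction}, $\Sigma_0$ and $\Sigma_1$ are smoothly isotopic in $N\natural W_{g,1}$ for some $g$, relative to the boundary. Gluing the ball back in gives the required isotopy of $X\# W_g$. \qed

\end{document}
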